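\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\NF}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{{\rm lo}}
\newcommand{\hi}{{\rm hi}}
\newcommand{\far}{{\rm far}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\divider}[1]{\par\medskip\noindent$\bullet\quad$\textbf{#1}\par\smallskip}

\title{Global regularity of wave maps with small $\dot B^{n/2}_{2,\infty}$ norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
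We prove that smooth wave maps from $\R^{1+n}$, $n\ge2$, into a compact Riemannian manifold exist for all time whenever the data is small in $\dot B^{n/2}_{2,\infty}\times\dot B^{n/2-1}_{2,\infty}$, the largest of the critical Besov spaces based on $L^2$. The critical Sobolev norm is unrestricted. In two dimensions the energy may thus be arbitrarily large, as long as no dyadic frequency block carries more than a fixed amount of it. The critical and all higher norms stay bounded by constant multiples of their initial values, and the flow is Lipschitz in a weaker norm, uniformly in time. The proof uses no gauge transformation.
\end{abstract}

\section{Introduction}

We fix an integer $n\ge2$ and a smooth compact Riemannian manifold $\M$ without boundary, isometrically embedded in $\R^m$. Constants are allowed to depend on these choices. Greek indices are raised with the Minkowski metric ${\rm diag}(-1,1,\dots,1)$, and repeated indices are summed. We write $\Box:=\partial^\alpha\partial_\alpha$ and $\nabla:=(\partial_t,\nabla_x)$.

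By a \emph{classical wave map} we mean a smooth map $\phi:I\times\R^n\to\M$, where $I$ is an interval, which is constant for large $x$ (locally uniformly in $t$) and solves
\begin{equation}\label{wm}
\Box\phi^i=-\Gamma^i_{jk}(\phi)\,\partial^\alpha\phi^j\partial_\alpha\phi^k .
\end{equation}
Here $\Gamma(p)$ is, up to sign, the second fundamental form at $p$, composed in each argument with the projection onto $T_p\M$. We extend $\Gamma$ smoothly to $\R^m$, keeping it symmetric in $j,k$. Since its values on $\M$ are normal vectors,
\begin{equation}\label{normal}
\Gamma^i_{jk}(\phi)\,\partial_\alpha\phi^i=0 .
\end{equation}
Put $\phi[t]:=(\phi(t),\partial_t\phi(t))$. \emph{Classical data} is a smooth map $\phi[0]:\R^n\to T\M$ which equals some $(p,0)$ off a compact set. With $P_\lambda$ the Littlewood--Paley projection to $|\xi|\sim\lambda\in2^\Z$, we denote the $\dot B^s_{2,q}\times\dot B^{s-1}_{2,q}$ norm by
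\[
\|\phi[t]\|_{\B^s_q}:=\big\|\lambda^{s-1}\|P_\lambda\nabla\phi(t)\|_{L^2_x}\big\|_{\ell^q_\lambda}.
\]
For $q=2$ this is equivalent to the $\dot H^s\times\dot H^{s-1}$ norm. Our result is the following.

\begin{theorem}\label{main}
There is $\eps_0>0$, depending only on $n$ and $\M$, such that all classical data with
\begin{equation}\label{small}
\|\phi[0]\|_{\B^{n/2}_\infty}\le\eps_0
\end{equation}
extends to a classical wave map on $\R^{1+n}$. For every $s\ge\frac n2-\frac1{100}$ and $1\le q\le\infty$,
\begin{equation}\label{bound}
\sup_{t\in\R}\|\phi[t]\|_{\B^s_q}\le C_s\|\phi[0]\|_{\B^s_q}.
\end{equation}
If $\phi,\phi'$ are two such wave maps with the same value at spatial infinity, then
\begin{equation}\label{lip}
\sup_{t\in\R}\|(\phi-\phi')[t]\|_{\B^{n/2-1/100}_\infty}\le C\|(\phi-\phi')[0]\|_{\B^{n/2-1/100}_\infty}.
\end{equation}
\end{theorem}

Global regularity for data small in $\B^{n/2}_1$ is due to Tataru \cite{Tat1}; see Candy and Herr \cite{CH} for another proof. Tao \cite{Tao} reached $\B^{n/2}_2$ for spheres, and observed that his argument does not reach the larger Besov spaces. Other targets were treated in \cite{KR,SS,NSU,Kr}, and all compact targets in all dimensions $n\ge2$ by Tataru \cite{Tat2}.

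The closest earlier result without symmetry is that of Sterbenz and Tataru \cite[Corollary 1.7 and Remark 1.6]{ST1}. For $n=2$ they prove global regularity under \eqref{small}, but with $\eps_0$ replaced by a function of the energy $E$, of the form $\exp(-C\exp(E^C))$. They remark that a similar result holds in higher dimensions. Theorem \ref{main} removes the dependence on $E$. For equivariant maps, a small data theory in $\dot B^{n/2}_{2,\infty}$ was developed by Germain \cite{Ge}; see Planchon \cite{Pl} for power nonlinearities.

When $n=2$, the large data theory \cite{ST2,KS,Tao7} gives regularity below the least energy of a non-constant harmonic map $\R^2\to\M$, and for all data if there is no such map. In the latter case the new content of Theorem \ref{main} is that the bounds do not depend on the energy. For general targets, smallness cannot be dropped from \eqref{small}, by the blowup results of \cite{Sh,KST,RS}.

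For an example, let $f$ be a non-zero bump function on $\{1<|x|<2\}$ with values in $T_p\M$, and take
\[
\phi(0,x)=\exp_p\Big(\epsilon\sum_{j=1}^Jf(2^jx)\Big),\qquad\partial_t\phi(0)=0 .
\]
The norm in \eqref{small} is $O(\epsilon)$ uniformly in $J$, whereas the $\dot H^{n/2}$ norm tends to infinity with $J$. By \eqref{lip} the solutions converge as $J\to\infty$. More generally, \eqref{lip} extends the flow uniquely to limits of our data in the weaker norm. We make no claim of uniqueness among arbitrary weak solutions.

We now describe the difficulty and the method. A unit frequency piece $\psi$ of $\phi$ obeys
\begin{equation}\label{model}
\Box\psi+2A^\alpha\partial_\alpha\psi=\hbox{error},
\end{equation}
with $A$ antisymmetric and of low frequency \cite{Tao,Tat2}. The gauge transformation of \cite{Tao} cannot remove the curvature of $A$. If the piece of $\phi$ at frequency $\mu$ has size $c_\mu$, the curvature costs $\sum_\mu c_\mu^2$, and \eqref{small} gives no control of this sum. We therefore leave $A$ in the equation, and control $\psi$ mainly through quadratic quantities that do not notice a slowly varying rotation. These are the energy, and the fluxes of the angular pieces of $\psi$ through \emph{curved} hypersurfaces transverse to their direction of travel. In the corresponding conservation laws $A$ enters essentially only through its derivatives, and the sum over $\mu$ becomes geometric. The fluxes imply bilinear $L^2$ estimates (Lemma \ref{transversal}), and so take the place of the null frame spaces of \cite{Tat1,Tao}. The price is a small power loss at small angles and small modulations, which the nonlinear estimates can absorb.

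Several ingredients have antecedents. The derivation of \eqref{model}, frequency envelopes, and the passage from products to null forms by duality follow \cite{Tao,Tat1,Tat2}. Moser estimates and weak Lipschitz bounds for wave maps were proved, in other spaces, in \cite{Tat2}. Sterbenz and Tataru \cite{ST1} already used approximate conservation of energy and of characteristic energy to treat \eqref{model} with large $A$. Physical space proofs of bilinear estimates appear in \cite{KRT}, in Hernandez \cite{He} (with Lipschitz tubes), and in Wang and Zhou \cite{WZ}. Ifrim and Tataru \cite{IT} close a nonlinear bootstrap with frequency localized density--flux identities. Our weights resemble the ghost weight of Alinhac \cite{Al}. For Schr\"odinger equations, Bejenaru \cite{Be} constructs by different means a space whose dual can hold the forcing term, as ours does. The only outside result that we use, beyond standard Littlewood--Paley theory, is classical local existence.

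Sections \ref{notation-sec}--\ref{para-sec} reduce Theorem \ref{main} to a list of estimates, Theorem \ref{spaces}. These are proved in Sections \ref{flux-sec}--\ref{energy-sec}.

\section{Notation and preliminary reduction}\label{notation-sec}

We use the constants
\[
\gamma:=\tfrac1{100},\qquad\delta:=2\gamma,\qquad\sigma:=10^{-4}/n,\qquad\ell:=2^{-10},
\]
and $0<\eps_0\ll\eps\ll1$, to be chosen depending on $n$ and $\M$. The parameters $\lambda,\mu,\nu,d,\theta,\rho$ range over $2^\Z$. We put $\jb{x}:=\max(1,x)$. Unmarked integrals and the norms $\|\cdot\|_2$, $\|\cdot\|_\infty$ are over $\R^{1+n}$. The dot product on ${\bf C}^m$ is bilinear, and
\[
\NF(u,v):=\partial^\alpha u\,\partial_\alpha v=\tfrac12\big(\Box(uv)-u\Box v-v\Box u\big).
\]

Let $\Xi=(\tau,\xi)$ be the spacetime frequency, normalized so that $\nabla$ has symbol $i\Xi$. The \emph{modulation} of $\Xi$ is $||\tau|-|\xi||$. Fix an even bump function $0\le\chi_0\le1$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $P_{\le\lambda}$, $T_{\le R}$ (for any $R>0$) and $Q_{\le d}$ have the symbols
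\[
\chi_0(|\xi|/\lambda),\qquad\chi_0(\tau/R),\qquad1-\prod_\pm\big(1-\chi_0((\tau\pm|\xi|)/d)\big).
\]
Set $P_\lambda:=P_{\le\lambda}-P_{\le\lambda/2}$, $Q_d:=Q_{\le d}-Q_{\le d/2}$ and $Q_{>d}:=1-Q_{\le d}$. Thus $Q_d$ localizes the modulation to $[d/2,2d]$. Conjugating by $e^{\pm it|D|}$, where $|D|=\sqrt{-\Delta}$, shows that $Q_{\le d}$ is uniformly bounded on $L^\infty_tL^2_x$. By Cauchy--Schwarz in $\tau$,
\begin{equation}\label{modbern}
\|u\|_{L^\infty_tL^2_x}\lesssim d^{1/2}\|u\|_2\qquad\hbox{if $u$ has modulation $\lesssim d$.}
\end{equation}
We abbreviate $\phi_\lambda:=P_\lambda\phi$, $\phi_{\le\lambda}:=P_{\le\lambda}\phi$, $\phi_\lo:=\phi_{\le\ell}$, $\phi_\hi:=\phi-\phi_\lo$, and likewise for other functions. Numerical subscripts, as in $u_1,u_2$, are only labels. Let $\tilde P$ be a smooth radial multiplier supported in $\frac14\le|\xi|\le4$ and equal to $1$ on $\frac13\le|\xi|\le3$. We say that $u$ \emph{has frequency $\lambda$} if $u\in L^2(\R^{1+n})$ has Fourier support in $\lambda/8\le|\xi|\le8\lambda$.

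As in \cite{Tao}, $L(f_1,\dots,f_k)$ stands for an average of products of spatial translates of components of the $f_j$. The averaging measure has mass $O(1)$ and is independent of any Greek index. By the fundamental theorem of calculus,
\begin{equation}\label{comm}
P_1(fg)=fP_1g+L(\nabla_xf,g).
\end{equation}

For $M\ge\delta$, an \emph{$M$-envelope} is a positive sequence with $c_\mu\le c_\lambda\max((\mu/\lambda)^\delta,(\lambda/\mu)^M)$ for all $\lambda,\mu$. A bounded non-negative sequence $a\ne0$ lies below the $M$-envelope
\[
a^{(M)}_\lambda:=\sup_\mu a_\mu\min\big((\lambda/\mu)^\delta,(\mu/\lambda)^M\big),
\]
which has the same supremum. Writing $\|a\|_{r,q}:=\|\lambda^ra_\lambda\|_{\ell^q}$, we have by Young's inequality
\begin{equation}\label{young}
\|a^{(M)}\|_{r,q}\lesssim\big(1+(r+\delta)^{-1}+(M-r)^{-1}\big)\|a\|_{r,q}\qquad(-\delta<r<M).
\end{equation}

Classical data has a unique local classical solution, which persists as long as $\nabla\phi$ stays bounded; see e.g.\ \cite{SSbook}. The norm $\B^{n/2+1}_1$ controls $\|\nabla\phi(t)\|_{L^\infty_x}$. By time reversal, it therefore suffices to prove \eqref{bound} and \eqref{lip} for classical wave maps on an interval $I=[0,T]$, with constants independent of $T$.

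Let $u$ be smooth on $I\times\R^n$ and constant off a compact set. For $t\notin I$, with $t_*$ the nearest endpoint of $I$, we set
\[
u(t):=\chi_0\big((t-t_*)|D|\big)\big(u(t_*)+(t-t_*)\partial_tu(t_*)\big),
\]
and say that $u$ is \emph{extended from $I$}. The extension is $C^1$, and it commutes with $P_\lambda$ and with dilations. The piece $u_\lambda(t)$ vanishes for $|t-t_*|>4/\lambda$. For $t\notin I$ we have
\begin{align}
\|\nabla u_\lambda(t)\|_{L^2_x}+\lambda^{-1}\|\Box u_\lambda(t)\|_{L^2_x}&\lesssim\|\nabla u_\lambda(t_*)\|_{L^2_x},\label{ext}\\
\|u(t)\|_{L^\infty_x}&\lesssim\|u(t_*)\|_{L^\infty_x}+\|u[t_*]\|_{\B^{n/2}_\infty}.\label{extsup}
\end{align}
Also $\|\nabla u(t)\|_{L^2_x}=O(|t|^{-n/2})$ for large $t$, and $\sum_\lambda\nabla u_\lambda$ converges to $\nabla u$ in $(L^2\cap L^\infty)(\R^{1+n})$. This justifies the dyadic expansions below.

\section{The function spaces, and key estimates}

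In Section \ref{construction-sec} we shall define a norm $W_\lambda$ on functions of frequency $\lambda$. A \emph{test function} is an element of $W_1$ with Fourier support in $\frac14\le|\xi|\le4$. We set
\begin{gather*}
\|u\|_{S_\lambda}:=\lambda^{-1}\|\nabla u\|_{W_\lambda},\qquad
\|\Psi\|_S:=\|\Psi\|_\infty+\sup_\mu\|\Psi_\mu\|_{S_\mu},\\
\|F\|_N:=\sup\Big\{\Big|\int F\cdot v\Big|:\ v\hbox{ a test function},\ \|v\|_{W_1}\le1\Big\}.
\end{gather*}
Functions measured in $S$ are always of the form ${\rm const}+\sum_\mu\Psi_\mu$.

\begin{theorem}\label{spaces}
The norms $W_\lambda$ can be chosen so that the following hold.
\begin{itemize}
\item (Invariance) $W_\lambda$ is invariant under spacetime translations and complex conjugation, and $\|u(\lambda\cdot)\|_{W_\lambda}=\|u\|_{W_1}$. If $u$ has both frequency $\lambda$ and frequency $\lambda'$, its $W_\lambda$ and $W_{\lambda'}$ norms are comparable. Moreover
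\begin{equation}\label{control}
\lambda^{n/2}\|u\|_{L^\infty_tL^2_x}\le\|u\|_{W_\lambda}\lesssim\|u\|_{S_\lambda}.
\end{equation}

\item (Product estimate) If $g=\sum_\lambda g_\lambda$, then
\begin{equation}\label{product}
\|P_1(\Psi g)\|_{W_1}\lesssim\|\Psi_\lo\|_S\sum_{\lambda\sim1}\|g_\lambda\|_{W_\lambda}
+\sum_\lambda\sum_{\mu\sim\jb\lambda}\min(\lambda^{-\frac12},\lambda^{-\frac75})\|\Psi_\mu\|_{W_\mu}\|g_\lambda\|_{W_\lambda}.
\end{equation}

\item (Moser estimate) Let $\phi$ be extended from $I$, with values in a real Euclidean space. Suppose that $|\phi|\lesssim1$ and $\|\phi_\lambda\|_{S_\lambda}\le c_\lambda\le1$ for an $M$-envelope $c$. Then for smooth $f$,
\begin{equation}\label{moser}
\|P_\lambda f(\phi)\|_{S_\lambda}\lesssim_{f,M}c_\lambda .
\end{equation}

\item (Trilinear estimates) Let $\lambda_1\le\lambda_2$ and $\|u_1\|_{S_{\lambda_1}},\|u_2\|_{S_{\lambda_2}}\le1$. If $\Psi$ has Fourier support in $|\xi|\le2\ell$, then
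\begin{equation}\label{tri1}
\|\Psi\,\NF(u_1,u_2)\|_N\lesssim\lambda_2^{-1/3}(\lambda_2/\lambda_1)^{2\sigma}\|\Psi\|_S .
\end{equation}
If $u_3$ has frequency $\lambda_3$, then
\begin{equation}\label{tri2}
\|u_3\,\NF(u_1,u_2)\|_N\lesssim(\lambda_1/\lambda_2)^{1/20}\min(\lambda_2,\lambda_2^{-1})^{1/5}\lambda_3^{-1/8}\|u_3\|_{W_{\lambda_3}}.
\end{equation}

\item (Energy estimate) If $u$ has compact support in time and Fourier support in $\lambda/2\le|\xi|\le2\lambda$, then
\begin{equation}\label{energy}
\|u\|_{S_\lambda}\lesssim\lambda^{n/2-1}\|\Box u\|_{L^1_tL^2_x}.
\end{equation}

\item (Covariant energy estimate) Let $u,\phi$ be $\R^m$-valued and extended from $I$, with $\sup_\mu\|\phi_\mu\|_{S_\mu}\le\eps$. Let $\Omega=(\Omega_k)_{k=1}^m$ be real antisymmetric matrix fields with $\|\Omega\|_S\le C_0$. Suppose that $\psi=P_1u$ solves
\begin{equation}\label{para}
\Box\psi+2\Omega_{k,\lo}\,\partial^\alpha\phi^k_\lo\,\partial_\alpha\psi=\E\qquad\hbox{on }I\times\R^n
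\end{equation}
for some $\E\in L^2(\R^{1+n})$. If $\eps$ is small enough depending on $C_0$, then
\begin{equation}\label{covariant}
\|\psi\|_{S_1}\lesssim_{C_0}\|\nabla\psi(0)\|_{L^2_x}+\|\E\|_N .
\end{equation}
\end{itemize}
\end{theorem}

The central estimate is \eqref{covariant}, in which no summability of the $\phi_\mu$ is assumed. By translation invariance, convolution with a measure of mass $O(1)$ is bounded in all of these norms, and \eqref{tri1}, \eqref{tri2} apply to the corresponding $L$ expressions. We use this without further comment.

\section{The main proposition}

For a classical wave map $\phi$ on $I$, extended from $I$, write
\[
a_\lambda:=\|\phi_\lambda\|_{S_\lambda},\qquad e_\lambda:=\lambda^{n/2-1}\|\nabla\phi_\lambda(0)\|_{L^2_x}.
\]
By \eqref{energy}, \eqref{ext} and Bernstein's inequality, $a_\lambda\lesssim_{\phi,T,k}\min(\lambda,\lambda^{-k})$ for every $k$. So all the sequence norms below are finite.

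\begin{proposition}[Main Proposition]\label{reduced}
Suppose that $\sup_\lambda a_\lambda\le\eps$. Then for every $M\ge\delta$,
\begin{equation}\label{improve}
a_\lambda\le Ce_\lambda+C_M\,a^{(\delta)}_\lambda a^{(M)}_\lambda .
\end{equation}
If $\phi'$ satisfies the same hypothesis and agrees with $\phi$ at spatial infinity, then
\begin{equation}\label{difference}
\sup_\lambda\lambda^{-\gamma}\|\phi_\lambda-\phi'_\lambda\|_{S_\lambda}\lesssim\|(\phi-\phi')[0]\|_{\B^{n/2-\gamma}_\infty}.
\end{equation}
\end{proposition}

Let us deduce Theorem \ref{main}. For $0\le t\le T$, let $Z(t)$ be the value of $\sup_\lambda a_\lambda$ for the extension from $[0,t]$. By \eqref{energy} and \eqref{ext}, $Z(0)\lesssim\eps_0$. Apply the same estimates to the difference of the extensions from $[0,t']$ and $[0,t]$. Together with \eqref{control} and the usual energy inequality on $[t,t']$, this gives
\[
Z(t')\le CZ(t)+C_{\phi,T}(t'-t)\qquad(0\le t\le t'\le T).
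\]
By \eqref{improve} with $M=\delta$, the bound $Z(t)\le\eps$ implies $Z(t)\le2C\eps_0$. If $\eps_0\ll\eps$, we can therefore advance in sufficiently short steps of equal length, and conclude that $Z(T)\le\eps$. Now \eqref{lip} follows from \eqref{difference} and \eqref{control}.

For \eqref{bound} it suffices to show that $\|a\|_{r,q}\lesssim_r\|e\|_{r,q}$ for $r\ge-\gamma$. If $|r|\le\gamma$, then \eqref{improve} and \eqref{young} give $\|a\|_{r,q}\lesssim\|e\|_{r,q}+\eps\|a\|_{r,q}$ with a uniform constant, and we absorb the last term. If $r>\gamma$, assume inductively that the claim holds for $r-\gamma$, and take $M=r+1$. Then
\[
\|a\|_{r,q}\lesssim_r\|e\|_{r,q}+\|a\|_{\gamma,\infty}\|a\|_{r-\gamma,q}\lesssim_r\|e\|_{r,q}+\|e\|_{\gamma,1}\|e\|_{r-\gamma,1}.
\]
For $0<r'<r$ we have $\|e\|_{r',1}\lesssim_{r,r'}\|e\|_{0,\infty}^{1-r'/r}\|e\|_{r,\infty}^{r'/r}$. Hence the last product is $O_r(\eps_0\|e\|_{r,\infty})$. This closes the induction and proves Theorem \ref{main}.

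\section{Paralinearization: The proof of Proposition \ref{reduced}}\label{para-sec}

\divider{Step 0. Scaling.}
By dyadic scaling, it is enough to estimate the piece $\psi:=P_1\phi$. Put $\Psi:=\Gamma(\phi)$ and $b_\mu:=\|\Psi_\mu\|_{S_\mu}$. By \eqref{extsup} and \eqref{moser},
\begin{equation}\label{psibound}
\|\Psi\|_S\lesssim1,\qquad b_\mu\lesssim_Ma^{(M)}_\mu .
\end{equation}

\divider{Step 1. Derive the equation for $\psi$.}
We claim that \eqref{para} holds with $(\Omega_k)_{ij}:=\Psi^i_{jk}-\Psi^j_{ik}$, and with $\E$ a sum of terms of the four types
\begin{equation}\label{types}
\begin{gathered}
L(\Psi_\hi,\partial^\alpha\phi,\partial_\alpha\phi),\qquad L(\Psi_\lo,\partial^\alpha\phi_\hi,\partial_\alpha\phi_\hi),\\
L(\nabla_x\Psi_\lo,\partial^\alpha\phi_\lo,\partial_\alpha\tilde P\phi),\qquad L(\Psi_\lo,\partial^\alpha\nabla_x\phi_\lo,\partial_\alpha\tilde P\phi),
\end{gathered}
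\end{equation}
whose averaging measures do not depend on $\phi$.

Apply $P_1$ to \eqref{wm}, and split each factor into low and high parts. The term with three low factors vanishes. Apart from terms of the first two types, there remains
\[
-2P_1\big(\Psi^i_{jk,\lo}\,\partial^\alpha\phi^k_\lo\,\partial_\alpha\tilde P\phi^j\big).
\]
By \eqref{comm}, this is $-2\Psi^i_{jk,\lo}\partial^\alpha\phi^k_\lo\partial_\alpha\psi^j$ plus terms of the last two types. Next, \eqref{normal} gives
\[
\partial^\alpha\phi^k_\lo\,P_1\big(\Psi^j_{ik}\partial_\alpha\phi^j\big)=0\qquad\hbox{on }I\times\R^n .
\]
Splitting $\Psi$ and using \eqref{comm} again, we find that on this slab $\Psi^j_{ik,\lo}\partial^\alpha\phi^k_\lo\partial_\alpha\psi^j$ is a sum of terms of the first and third types. The claim follows.

\divider{Step 2. Estimate the errors.}
Use \eqref{tri2} for the first and third types, and \eqref{tri1} for the other two. This gives
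\begin{equation}\label{errors}
\begin{aligned}
\|\E\|_N\lesssim{}&\sum_{\mu>\ell}\ \sum_{\lambda_1\le\lambda_2}\mu^{-1/8}(\lambda_1/\lambda_2)^{1/20}\min(\lambda_2,\lambda_2^{-1})^{1/5}\,b_\mu a_{\lambda_1}a_{\lambda_2}\\
&+\|\Psi_\lo\|_S\sum_{\ell<\lambda_1\le\lambda_2}\lambda_2^{-1/4}a_{\lambda_1}a_{\lambda_2}\\
&+\Big(\sum_{\mu\le\ell}\mu^{7/8}b_\mu+\|\Psi_\lo\|_S\Big)\sum_{\lambda_1\le\ell}\ \sum_{\lambda_2\sim1}\lambda_1^{1/20}a_{\lambda_1}a_{\lambda_2}.
\end{aligned}
\end{equation}
We have $a_\lambda\le(\lambda+\lambda^{-1})^\delta a_1^{(\delta)}$ for all $\lambda$. By \eqref{psibound}, we also have $a_\lambda+b_\lambda\lesssim_M\lambda^\delta a_1^{(M)}$ for $\lambda>\ell$. Since $\delta<1/20$, each line of \eqref{errors} is $O_M(a_1^{(\delta)}a_1^{(M)})$. Now \eqref{improve} follows from \eqref{covariant}.

\divider{Step 3. Differences.}
Put $h:=\phi-\phi'$, and let $B$ be the left-hand side of \eqref{difference}. Since $h$ vanishes at spatial infinity, $\|h_{\le\nu}\|_S\lesssim B\nu^\gamma$. We can write $\Psi-\Psi'=Fh$, where $F$ is a smooth function of $(\phi,\phi')$, so that $\|F\|_S\lesssim1$ by \eqref{moser}. Apply \eqref{product} to $F\nabla h$ and to $h\nabla F$, and rescale. This gives
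\[
\|(\Psi-\Psi')_\mu\|_{S_\mu}\lesssim B\mu^\gamma,\qquad\hbox{and hence}\qquad\|(\Psi-\Psi')_{\le\nu}\|_S\lesssim B\nu^\gamma .
\]
The function $P_1h$ solves \eqref{para} with the right-hand side
\[
(\E-\E')-2(\Omega-\Omega')_\lo\,\NF(\phi_\lo,\psi')-2\Omega'_\lo\,\NF(h_\lo,\psi').
\]
The first term is a sum of expressions \eqref{types} in which one argument is a difference. The sums in \eqref{errors} still converge with the extra power $\gamma$, and at least one factor is $O(\eps)$. Thus $\|\E-\E'\|_N\lesssim\eps B$.

In the second term consider a piece $\phi_\mu$ with $\mu\le\ell$, and split $(\Omega-\Omega')_\lo$ at a frequency $\nu\sim\mu^{1/4}$. Use \eqref{tri1} below $\nu$ and \eqref{tri2} above $\nu$. The resulting bound $\eps B(\mu^{\gamma/4-2\sigma}+\mu^{1/20-1/32})$ is summable in $\mu$. By \eqref{tri1}, the third term has norm $\lesssim\eps B\sum_{\mu\le\ell}\mu^{\gamma-2\sigma}$.

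Therefore \eqref{covariant} gives $\|P_1h\|_{S_1}\lesssim\|\nabla P_1h(0)\|_{L^2_x}+\eps B$. Rescaling, taking the supremum over frequencies and absorbing $\eps B$, we obtain \eqref{difference}. \qed

\medskip
The rest of the paper proves Theorem \ref{spaces}.

\section{Flux norms}\label{flux-sec}

Let $K$ be a large power of two, depending only on $n$, which is fixed in Lemma \ref{flux}. Angular scales $\theta$ always satisfy $\theta\le\theta_0:=K^{-2}$. Let $\K_\theta$ be the set of pairs $\kappa=(\tau_\kappa,\omega_\kappa)$ with $\tau_\kappa\in\pm2^{\Z/K}$, $\omega_\kappa\in\theta\Z^n$ and $\frac14\le|\omega_\kappa|\le4$. To $\kappa$ we attach the parallelepiped
\[
B_\kappa:=\big\{\Xi:\ |\tau-\tau_\kappa|\le|\tau_\kappa|/K,\ \ |\xi+\tau\omega_\kappa|_\infty\le2\theta|\tau_\kappa|\big\}.
\]
On it the \emph{velocity} $-\xi/\tau$ equals $\omega_\kappa+O(\theta)$. The concentric dilates $10B_\kappa$ have bounded overlap.

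Choose a real $\chi\in C_c^\infty((-1,1))$ with $\sum_{j\in\Z}\chi(\cdot-j)=1$, and let $P_\kappa$ have the symbol
\[
1_{\tau/\tau_\kappa>0}\ \chi\big(K\log_2(\tau/\tau_\kappa)\big)\prod_{j=1}^n\chi\big((\xi_j/\tau+\omega_{\kappa,j})/\theta\big).
\]
This is a bump function adapted to $B_\kappa$. Its kernel has $L^1$ norm $O(1)$, and first moment $O(\theta^{-1})$ when $|\tau_\kappa|\sim1$. The symbols sum to $1$ on $\frac12\le|\xi|/|\tau|\le2$. So if $u$ has frequency $1$, then
\[
u^\far:=u-\sum_{\kappa\in\K_\theta}P_\kappa u
\]
has modulation $\gtrsim1$.

Put $V_\kappa:=\partial_t+\omega_\kappa\cdot\nabla_x$. A \emph{$\kappa$-weight} is a smooth function $w:\R^{1+n}\to[0,1]$, with bounded derivatives, such that
\[
V_\kappa w\ge K\theta|\nabla w| .
\]
Translates and averages of $\kappa$-weights are $\kappa$-weights. We define
\[
[z]_\kappa^2:=\sup_w\int|z|^2\,V_\kappa w,\qquad Y_\theta(u)^2:=\sum_{\kappa\in\K_\theta}[P_\kappa u]_\kappa^2,
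\]
where $w$ ranges over $\kappa$-weights. The integral is an average of fluxes through the level sets of $w$.

The norm $[z]_\kappa$ is translation invariant, is monotone in $|z|$, and scales like the $L^2_x$ norm. Integration by parts shows that it is finite if $z\in L^2$ has compact Fourier support. Weights depending only on $t$ show that $\|z\|_{L^\infty_tL^2_x}\le[z]_\kappa$. We also have the nesting property
\begin{equation}\label{nest}
[z]_\kappa\lesssim[z]_{\kappa'}\qquad\hbox{if }\kappa\in\K_\theta,\ \kappa'\in\K_\rho,\ \rho\le\theta/2,\ B_\kappa\cap10B_{\kappa'}\ne\emptyset .
\end{equation}
Indeed $|\omega_\kappa-\omega_{\kappa'}|\le C_n\theta$. Hence, for large $K$, each $\kappa$-weight satisfies $V_{\kappa'}w\ge\frac12V_\kappa w\ge K\rho|\nabla w|$.

For the next lemma we introduce the form
\[
\F_w(z,y):=\int w\,(z\cdot\Box\bar y-\Box z\cdot\bar y)=\int\partial^\alpha w\,(\partial_\alpha z\cdot\bar y-z\cdot\partial_\alpha\bar y).
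\]

\begin{lemma}[Flux identity]\label{flux}
Let $|\tau_\kappa|\sim1$, and let $z,y\in L^2$ have Fourier support in $10B_\kappa$. For every $\kappa$-weight $w$,
\begin{equation}\label{fluxupper}
|\F_w(z,y)|\lesssim[z]_\kappa[y]_\kappa,\qquad|\F_w(z,z)|\lesssim[z]_\kappa\Big(\int|z|^2V_\kappa w\Big)^{1/2}.
\end{equation}
Conversely,
\begin{equation}\label{fluxlower}
[z]_\kappa^2\lesssim\sup_w|\F_w(z,z)|=2\sup_w\Big|\Ima\int w\,\Box z\cdot\bar z\Big|.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\partial^\alpha w\,\partial_\alpha z=-i\tau_\kappa(V_\kappa w)z-(V_\kappa w)(\partial_t-i\tau_\kappa)z+\nabla_xw\cdot(\nabla_x+\omega_\kappa\partial_t)z .
\]
Map $10B_\kappa$ affinely onto a unit cube. We see that $\partial_t-i\tau_\kappa$ and $\nabla_x+\omega_\kappa\partial_t$ act on $z$ by convolution with kernels of $L^1$ norm at most $C_n|\tau_\kappa|/K$ and $C_n\theta|\tau_\kappa|$ respectively, where $C_n$ is independent of $K$. Now use $|\nabla w|\le V_\kappa w/(K\theta)$, Cauchy--Schwarz and translation invariance:
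\[
\Big|\int\partial^\alpha w\,\partial_\alpha z\cdot\bar y+i\tau_\kappa\int(V_\kappa w)\,z\cdot\bar y\Big|\le\frac{2C_n|\tau_\kappa|}K\,[z]_\kappa\Big(\int|y|^2V_\kappa w\Big)^{1/2}.
\]
This estimate, together with its conjugate with $z$ and $y$ exchanged, gives \eqref{fluxupper}. It also gives
\[
|\F_w(z,z)|\ge2|\tau_\kappa|\Big(\int|z|^2V_\kappa w-\frac{2C_n}K[z]_\kappa^2\Big).
\]
We fix $K\ge4C_n$ and take the supremum in $w$.
\end{proof}

In particular $[z]_\kappa^2\lesssim\|\Box z\|_2\|z\|_2$. By bounded overlap, every $u$ of frequency $1$ obeys
\begin{equation}\label{embed}
Y_\theta(u)\lesssim\|u\|_2,\qquad Y_\theta(u)\lesssim\sum_d\min(1,d)^{1/2}\|Q_du\|_2 .
\end{equation}

The next lemma turns flux bounds into a bilinear estimate. No equation is involved. The proof is a continuous form of Mirsky's partition of an ordered set into antichains.

\begin{lemma}[Transversality]\label{transversal}
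Let $\kappa,\kappa'\in\K_\theta$, and write $\omega_\kappa-\omega_{\kappa'}=2\vartheta{\bf e}$ with $|{\bf e}|=1$. Suppose that $\vartheta\ge5K\theta$. Use coordinates $x=x_1{\bf e}+x'$ with $x'\perp{\bf e}$. If $z,z'\in L^2$ have compact Fourier support, then
\[
\big\|\,\|z\|_{L^2_{x'}}\|z'\|_{L^2_{x'}}\big\|_{L^2_{t,x_1}}\le\vartheta^{-1/2}[z]_\kappa[z']_{\kappa'} .
\]
\end{lemma}

\begin{proof}
Put $y:=(x_1-\frac12t(\omega_\kappa+\omega_{\kappa'})\cdot{\bf e})/\vartheta$. Regard $f:=\|z\|^2_{L^2_{x'}}$ and $g:=\|z'\|^2_{L^2_{x'}}$ as continuous functions of $(t,y)$. For $w=w(t,y)$ we have
\[
V_\kappa w=w_t+w_y,\qquad V_{\kappa'}w=w_t-w_y,\qquad|\nabla w|\le5\vartheta^{-1}(|w_t|+|w_y|).
\]
So for bounded smooth $w\ge0$ with bounded derivatives,
\begin{align}
\vartheta\iint f\,(w_t+w_y)\,dt\,dy&\le[z]_\kappa^2\sup w&&\hbox{if }w_t\ge0,\ w_y\ge0,\label{plane1}\\
\vartheta\iint g\,(w_t-w_y)\,dt\,dy&\le[z']_{\kappa'}^2\sup w&&\hbox{if }w_t\ge0,\ w_y\le0.\label{plane2}
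\end{align}
Call a path a \emph{staircase} if it consists of finitely many segments, each pointing in the positive $t$ or the positive $y$ direction. Prolong a staircase by half-lines parallel to the $t$ axis, and let $U$ be the region on the side of smaller $y$. Then $\partial_t1_U\ge0\ge\partial_y1_U$, and $(\partial_t-\partial_y)1_U$ is arclength on the prolonged path. Apply \eqref{plane2} to mollifications of $1_U$. It follows that the integral of $g$ along any staircase is at most $G:=[z']_{\kappa'}^2/\vartheta$.

Let $H(t,y)$ be the supremum of these integrals over staircases ending at $(t,y)$. Then $0\le H\le G$. Appending a segment shows that $H$ is non-decreasing in each variable, and that $H_t\ge g$ and $H_y\ge g$ as distributions. Apply \eqref{plane1} to mollifications of $H$, and use Fatou's lemma. We obtain $2\vartheta\iint fg\,dt\,dy\le G[z]_\kappa^2$. Since $dx_1=\vartheta\,dy$, the lemma follows.
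\end{proof}

\section{Construction of $W_\lambda$}\label{construction-sec}

For $s\in\{0,\sigma\}$ and $u$ of frequency $\lambda$, define
\begin{equation}\label{wdef}
\|u\|_{W^s_\lambda}:=\lambda^{n/2}\Big(\|u\|_{L^\infty_tL^2_x}+\sup_{d,\theta}\jb{\lambda/d}^{-s}\big(d^{1/2}\|Q_du\|_2+\theta^\gamma Y_\theta(Q_{\le d}u)\big)\Big).
\end{equation}
We set $W_\lambda:=W^\sigma_\lambda$. The invariance properties in Theorem \ref{spaces} and \eqref{control} are immediate. The stronger norm $W^0_\lambda$ is needed only in duality arguments. There we use the following consequence of \eqref{modbern}, \eqref{embed} and scaling:
\begin{equation}\label{atom}
\|y\|_{W^0_\lambda}\lesssim\lambda^{n/2}d^{1/2}\|y\|_2\qquad\hbox{if $y$ has frequency $\lambda$ and modulation $\sim d$.}
\end{equation}

At frequency $1$, write $\|u\|_X:=\sup_d\jb{1/d}^{-\sigma}d^{1/2}\|Q_du\|_2$. Then $\|u^\far\|_2\lesssim\|u\|_X$. By \eqref{embed}, for $d\lesssim1$,
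\begin{equation}\label{xbounds}
Y_\theta(Q_{>d}u)+d^{-1/2}\|\Box Q_{\le d}u\|_2\lesssim d^{-\sigma}\|u\|_X .
\end{equation}
For large $d$ we have $Y_\theta(Q_{>d}u)=0$. Consequently
\begin{equation}\label{wequiv}
\|u\|_{W_1}\sim\|u\|_{L^\infty_tL^2_x}+\|u\|_X+\sup_\theta\theta^\gamma Y_\theta(u).
\end{equation}

We call a function $\eta$ \emph{$\rho$-slow} if $|\eta|\lesssim1$ and $\eta$ has Fourier support in $|\Xi|\le2^{-10}\rho$. Such a factor changes modulations by at most $2^{-9}\rho$, so
\begin{equation}\label{shift}
Q_d(\eta v)=Q_d\Big(\eta\sum_{d'\sim d}Q_{d'}v\Big)\qquad(d\ge\rho).
\end{equation}
Fix a Schwartz function $j\ge0$ on $\R^{1+n}$ with integral $1$ and Fourier support in $|\Xi|\le2^{-10}$. Let $J_\rho$ be convolution with $j_\rho:=\rho^{n+1}j(\rho\,\cdot)$. It maps bounded functions to $\rho$-slow ones.

\begin{lemma}[Slow multipliers]\label{slow}
Let $u$ have frequency $1$, with $\|u\|_{L^\infty_tL^2_x}\lesssim1$ and $\|Q_du\|_2\lesssim d^{-1/2}$ for $d\ge1$. Suppose that for each $\rho\le1$ the function $u$ is a sum of $O(1)$ terms of the form $\eta v$ or $P_1(\eta v)$, and of a remainder $r$. Here each $\eta$ is $\rho$-slow, each $v$ is a test function with $\|v\|_{W_1}\lesssim1$, and
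\begin{equation}\label{remainder}
\|Q_dr\|_2\lesssim\rho^{-1/10-\sigma}d^{-2/5}\qquad(d\le\rho).
\end{equation}
Then $\|u\|_{W_1}\lesssim1$. Condition \eqref{remainder} holds in particular if $\|r\|_2\lesssim\rho^{-1/2}$.
\end{lemma}

\begin{proof}
Taking $\rho=d$ and using \eqref{shift}, we get $\|u\|_X\lesssim1$.

Given $\theta$, take $\rho=\theta/2$. For $d\ge\rho$, the bound on $\|u\|_X$ and \eqref{shift} give $\|Q_dr\|_2\lesssim d^{-1/2}\jb{1/d}^\sigma$. With \eqref{remainder} and \eqref{embed}, this yields $Y_\theta(r)\lesssim\theta^{-\sigma}$.

Next write $\eta v=\sum_{\kappa'\in\K_\rho}\eta P_{\kappa'}v+\eta v^\far$. The term $\eta P_{\kappa'}v$ has Fourier support in $10B_{\kappa'}$. Each of these boxes meets $O(1)$ of the boxes $B_\kappa$ with $\kappa\in\K_\theta$, and conversely. By \eqref{nest} and \eqref{embed},
\[
Y_\theta(\eta v)\lesssim Y_\rho(v)+\|v^\far\|_2\lesssim\theta^{-\gamma}.
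\]
The lemma now follows from \eqref{wequiv}.
\end{proof}

As a first application, let $I'$ be any time interval and $v$ a test function. Then
\begin{equation}\label{cutoff}
\|1_{I'}v\|_{W_1}\lesssim\|v\|_{W_1},\qquad\hbox{and hence}\qquad\|1_{I'}F\|_N\lesssim\|F\|_N .
\end{equation}
Indeed, $\|1_{I'}-J_\rho1_{I'}\|_{L^2_t}\lesssim\rho^{-1/2}$ for all $\rho$, so we may take $\eta=J_\rho1_{I'}$ in the lemma. The hypothesis for $d\ge1$ follows from the same splitting with $\rho=d$, and \eqref{shift}.

\section{The core product estimate}

\begin{lemma}\label{core}
Let $\lambda_1\le\lambda_2$, $\mu:=\min(\lambda,\lambda_1)$ and $s\in\{0,\sigma\}$. Then
\[
\lambda^{\frac n2}d^{\frac12}\|P_\lambda Q_d(u_1u_2)\|_2\lesssim\Big(\frac\lambda{\lambda_2}\Big)^{n-\frac35}\min\Big(1,\frac d\mu\Big)^{\frac1{10}}\Big\langle\frac{\lambda_2}{d+\lambda_1}\Big\rangle^s\|u_1\|_{W_{\lambda_1}}\|u_2\|_{W^s_{\lambda_2}} .
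\]
\end{lemma}

\begin{proof}
The left-hand side vanishes unless $\max(\lambda,\lambda_1)\sim\lambda_2$, in which case $\lambda\lambda_1\sim\mu\lambda_2$. Normalize the two norms on the right to be $\lambda_1^{n/2}$ and $\lambda_2^{n/2}$. Put $r:=\min(1,d/\mu)$ and
\[
E:=\jb{\lambda_1/d}^\sigma\jb{\lambda_2/d}^s\lesssim\Big(\frac{\lambda_2}{\lambda r}\Big)^{2\sigma}\Big\langle\frac{\lambda_2}{d+\lambda_1}\Big\rangle^s .
\]
It suffices to prove that
\begin{equation}\label{coregoal}
\|P_\lambda Q_d(u_1u_2)\|_2\lesssim\mu^{n/2}d^{-1/2}(\lambda_2/\lambda)^{1/2+2\gamma}\,r^{1/8}E .
\end{equation}

We need one identity. Let $\Xi_0=\Xi_1+\Xi_2$, $q_i:=\tau_i^2-|\xi_i|^2$ and $\omega_i:=-\xi_i/\tau_i$. Expanding both sides shows that
\begin{equation}\label{resonance}
q_0=\tau_1\tau_2|\omega_1-\omega_2|^2+\tau_0\Big(\frac{q_1}{\tau_1}+\frac{q_2}{\tau_2}\Big).
\end{equation}
Let $c$ be a small absolute dyadic constant, and let $D\ge d$ be dyadic with $D\sim dr^{-1/2}$. Split each input into $Q_{>D}u_i$, $(Q_{\le D}-Q_{\le cd})u_i$ and $Q_{\le cd}u_i$. We call these the far, middle and near parts. All are bounded in $L^\infty_tL^2_x$.

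\divider{Case 1. One input is far.}
At each time, Bernstein's inequality at the lowest frequency gives $\|P_\lambda(fg)\|_{L^2_x}\lesssim\mu^{n/2}\|f\|_{L^2_x}\|g\|_{L^2_x}$. Place the far input in $L^2_{t,x}$. The contribution is $\lesssim\mu^{n/2}D^{-1/2}E\sim\mu^{n/2}d^{-1/2}r^{1/4}E$.

\divider{Case 2. No input is far, and one is middle.}
A middle input has $L^2_{t,x}$ norm $O(d^{-1/2}E)$. If $r\gtrsim1$, we argue as in Case 1. If $r\ll1$, all three modulations are $O(D)$, and $D\ll\mu$. Then \eqref{resonance} and its permutations give $|\omega_i-\omega_j|^2\lesssim D/\mu\sim r^{1/2}$. Thus the lines spanned by $\xi_0,\xi_1,\xi_2$ make angles $O(r^{1/4})$.

Pair the product with an $L^2$ function, and decompose all three functions into spatial double sectors of aperture $r^{1/4}$. Each sector of one function interacts with $O(1)$ sectors of the others. On a sector, Bernstein's inequality improves by the factor $r^{(n-1)/8}\le r^{1/8}$. Summing over sectors by Cauchy--Schwarz at each time, we obtain the bound $\mu^{n/2}r^{1/8}d^{-1/2}E$.

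\divider{Case 3. Both inputs are near.}
The output has modulation at most $16\lambda_1+4cd$, so we may assume that $d\le64\lambda_1$. For small $c$ the inputs then lie in $\frac12\le|\xi|/|\tau|\le2$, and $|q_i/\tau_i|\le6cd$. Since $|q_0|\ge d|\tau_0|/2$ and $|q_0|\sim d(d+\lambda)$, the identity \eqref{resonance} forces
\[
|\omega_1-\omega_2|\sim\vartheta:=\Big(\frac{d(d+\lambda)}{\lambda_1\lambda_2}\Big)^{1/2}\lesssim1 .
\]
We have $\mu(d+\lambda)\gtrsim\lambda\max(d,\mu)$, because either $\mu=\lambda$ or $\mu=\lambda_1\gtrsim d$. It follows that
\begin{equation}\label{angle}
\mu\vartheta\gtrsim(\lambda/\lambda_2)\,d\,r^{-1/2},\qquad\hbox{and so}\qquad\vartheta\gtrsim(\lambda/\lambda_2)\,r^{1/2}.
\end{equation}

Decompose both inputs by the $P_\kappa$ with $\kappa\in\K_\theta$, where $\theta$ is comparable to a sufficiently small multiple of $\vartheta$. The interacting pairs $z,z'$ then satisfy the hypothesis of Lemma \ref{transversal}, with separation $\sim\vartheta$, and each box belongs to $O(1)$ pairs. Bernstein's inequality in the $x'$ variables, applied to $z$ if $\mu=\lambda_1$ and to the product if $\mu=\lambda$, gives
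\[
\|P_\lambda(zz')\|_2\lesssim\mu^{(n-1)/2}\big\|\,\|z\|_{L^2_{x'}}\|z'\|_{L^2_{x'}}\big\|_{L^2_{t,x_1}} .
\]
By Lemma \ref{transversal} and Cauchy--Schwarz, the contribution is
\[
\lesssim\mu^{(n-1)/2}\vartheta^{-1/2}\,Y_\theta(Q_{\le cd}u_1)\,Y_\theta(Q_{\le cd}u_2)\lesssim\mu^{n/2}(\mu\vartheta)^{-1/2}\vartheta^{-2\gamma}E .
\]
By \eqref{angle} this obeys \eqref{coregoal}, even with $r^{1/4-\gamma}$ in place of $r^{1/8}$.
\end{proof}

\section{Algebra estimates: The proof of (\ref{product}), (\ref{moser})}

\divider{Step 1. Low-high interactions.}
Let $\Psi$ have Fourier support in $|\xi|\le2\ell$, and let $v$ be a test function. We claim that
\begin{equation}\label{lowhigh}
\|\Psi v\|_{W_1}\lesssim\|\Psi\|_S\|v\|_{W_1},\qquad\|Q_d(\Psi v)\|_2\lesssim d^{-1/2}\|\Psi\|_S\|v\|_{W^0_1}.
\end{equation}
Normalize $\|\Psi\|_S=\|v\|_{W^s_1}=1$. For any $\rho$ put $\rho':=2^{-20}\rho$, and write
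\[
\Psi=\eta+\eta'+\sum_{\mu>\rho'}\Psi_\mu,\qquad\eta:=T_{\le2^8\rho'}\Psi_{\le\rho'} .
\]
Then $\eta$ is $\rho$-slow. Each piece $(1-T_{\le2^8\rho'})\Psi_\mu$ of $\eta'$ has time frequency and modulation $\gtrsim\rho$. By Bernstein's inequality and the bound on $\partial_t\Psi_\mu$,
\[
\|\eta'\|_{L^2_tL^\infty_x}\lesssim\sum_{\mu\le\rho'}(\mu/\rho)\rho^{-1/2}\lesssim\rho^{-1/2}.
\]
Thus for $d\le\rho$, Lemma \ref{core} gives
\[
\|Q_d((\Psi-\eta)v)\|_2\lesssim\rho^{-1/2}+d^{-1/2}\sum_{\rho'<\mu\le1}(d/\mu)^{1/10}\mu^{-s}\lesssim\jb{1/\rho}^s\rho^{-1/10}d^{-2/5}.
\]
Taking $\rho=d$ and using \eqref{shift}, we get $\|Q_d(\Psi v)\|_2\lesssim\jb{1/d}^sd^{-1/2}$ for all $d$. With $s=0$ this is the second claim. With $s=\sigma$, Lemma \ref{slow} now gives the first.

\divider{Step 2. Proof of (\ref{product}).}
The term $P_1(\Psi_\lo g)=P_1(\Psi_\lo\tilde Pg)$ is covered by \eqref{lowhigh}. A term $u=P_1(\Psi_\mu g_\lambda)$ with $\mu>\ell$ vanishes unless $\mu\sim\jb\lambda$. By Bernstein's inequality and Lemma \ref{core},
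\[
\|u\|_{L^\infty_tL^2_x}+\sup_d\min(1,d)^{-1/10}d^{1/2}\|Q_du\|_2\lesssim\min(\lambda^{-1/2},\lambda^{-7/5})\|\Psi_\mu\|_{W_\mu}\|g_\lambda\|_{W_\lambda}.
\]
By \eqref{embed}, the left-hand side controls $\|u\|_{W_1}$.

\divider{Step 3. A Strichartz estimate.}
Let $u$ be scalar with $\|u\|_{W_1}\le1$. By Bernstein's inequality, \eqref{modbern} and Lemma \ref{core},
\[
\|P_\lambda Q_d(u^2)\|_{L^{20}_tL^\infty_x}\lesssim\lambda^{n-3/5}d^{-1/20}\min(1,d/\lambda)^{1/10}.
\]
This is summable over $d$ and $\lambda\lesssim1$, so $\|u\|_{L^{40}_tL^\infty_x}\lesssim1$. Let $\phi$ be as in \eqref{moser}. Rescaling, we obtain for $h\in\R^{1+n}$
\begin{equation}\label{increments}
\|\phi-\phi(\cdot-h)\|_{L^{40}_tL^\infty_x}\lesssim\sum_\lambda\min(1,\lambda|h|)\lambda^{-1/40}\lesssim|h|^{1/40}.
\end{equation}

\divider{Step 4. Proof of (\ref{moser}).}
In this step constants may depend on $f$ and $M$. By scaling and the chain rule, it suffices to prove that
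\begin{equation}\label{mosergoal}
\|P_1(f(\phi)\nabla\phi)\|_{W_1}\lesssim c_1\qquad\hbox{for all smooth }f .
\end{equation}
For a multi-index $\beta$, put $g^\beta:=\phi^\beta\nabla\phi$. Induction on $|\beta|$, using \eqref{product} and its rescalings, gives
\begin{equation}\label{poly}
\|g^\beta_\lambda\|_{W_\lambda}\lesssim_\beta\lambda c_\lambda .
\end{equation}

We shall also use some fixed-time estimates. For $F$ on $\R^n$ equal to a constant plus a Schwartz function, put
\[
\|F\|_*:=\|F\|_{L^\infty_x}+\sup_\lambda c_\lambda^{-1}\lambda^{n/2}\|F_\lambda\|_{L^2_x}.
\]
Thus $\|\phi(t)\|_*\lesssim1$ for all $t$. The Littlewood--Paley trichotomy and Bernstein's inequality give
\begin{align}
\|FG\|_*&\lesssim\|F\|_{L^\infty_x}\|G\|_*+\|F\|_*\|G\|_{L^\infty_x},\label{tame}\\
\|P_1(Fg)\|_{L^2_x}&\lesssim c_1\|F\|_*\sum_\lambda\min(\lambda,\lambda^{-1})^{1/2}\,c_\lambda^{-1}\lambda^{n/2-1}\|g_\lambda\|_{L^2_x}.\label{fixed}
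\end{align}
Moreover $\|F\|_*\lesssim1$ implies $\|f(F)\|_*\lesssim1$. This is the standard telescoping argument. One writes $f(F_{\le\mu})-f(F_{\le\mu/2})=G^{(\mu)}F_\mu$ with $|\nabla_x^kG^{(\mu)}|\lesssim_k\mu^k$. Then $\|P_\lambda(G^{(\mu)}F_\mu)\|_{L^2_x}\lesssim_k\jb{\lambda/\mu}^{-k}\|F_\mu\|_{L^2_x}$, and one sums in $\mu$.

We now approximate $f$ by an averaged Taylor polynomial, a device from approximation theory \cite{DS}. Let $\phi^{h}:=\phi(\cdot-h)$. Expanding $f$ about $\phi^h$ to order $20$ gives
\[
f(\phi)=\sum_{|\beta|\le20}f_\beta(\phi^h)\,\phi^\beta+H_h,\qquad H_h=\sum_{|\beta|=21}f_\beta(\phi,\phi^h)(\phi-\phi^h)^\beta,
\]
with smooth $f_\beta$. By \eqref{tame}, $\|H_h(t)\|_*\lesssim\|(\phi-\phi^h)(t)\|_{L^\infty_x}^{20}$. By \eqref{increments}, this has $L^2_t$ norm $O(|h|^{1/2})$. Multiply by $\nabla\phi$, average against $j_\rho(h)\,dh$, and use \eqref{fixed}. For every $\rho$ we obtain
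\begin{equation}\label{taylor}
P_1(f(\phi)\nabla\phi)=\sum_{|\beta|\le20}P_1(\eta_\beta g^\beta)+r,\qquad\|r\|_2\lesssim\rho^{-1/2}c_1 .
\end{equation}
Here $\eta_\beta:=J_\rho f_\beta(\phi)$ is $\rho$-slow, and $\sup_t\|\eta_\beta(t)\|_*\lesssim1$.

We check the hypotheses of Lemma \ref{slow} for the left-hand side of \eqref{taylor}, divided by $c_1$. The $L^\infty_tL^2_x$ bound follows from \eqref{fixed}. For $d\ge1$, take $\rho=d$. After applying $Q_d$, we may replace $g^\beta$ by $\sum_{d'\sim d}Q_{d'}g^\beta_{\le8d}$, thanks to \eqref{shift}. Then \eqref{fixed} and \eqref{poly} give the bound $d^{-1/2}c_1$. Finally, for $\rho\le1$ we may replace $g^\beta$ in \eqref{taylor} by the test function $\tilde Pg^\beta$, which has norm $O(c_1)$. This proves \eqref{mosergoal}.

\section{Null forms: The proof of (\ref{tri1}), (\ref{tri2})}

\divider{Step 1. Two dual forms of the product estimate.}
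Let $f,f',f''$ have frequencies $\lambda$ and $\lambda'\le\lambda''$. Let $\Lambda$ and $\mu$ be the largest and the smallest of the three. Suppose that $\|f'\|_{W_{\lambda'}},\|f''\|_{W^{s''}_{\lambda''}}\le1$. Lemma \ref{core} gives
\[
\Big|\int ff'f''\Big|\lesssim\Lambda^{-n}\Big(\frac\Lambda\lambda\Big)^{3/5}\sum_d\lambda^{n/2}d^{-1/2}\|Q_df\|_2\min\Big(1,\frac d\mu\Big)^{1/10}\Big\langle\frac\Lambda{d+\lambda'}\Big\rangle^{s''}.
\]
If $f$ has modulation $\ge D\ge\lambda$, then $d+\lambda'\gtrsim\Lambda$ whenever the contribution is non-zero. Hence
\begin{equation}\label{highmod}
\Big|\int ff'f''\Big|\lesssim\Lambda^{-n}(\Lambda/\lambda)^{3/5}D^{-1}\|f\|_{W_\lambda}.
\end{equation}
Suppose instead that $f$ has time frequency $O(\Lambda)$, so that only $d\lesssim\Lambda$ occurs. Use $\|Q_d\Box f\|_2\lesssim d\|Q_d\nabla f\|_2$, and bound the two losses together by $(\Lambda/d)^{s+s''}$. Provided that $s+s''>0$, we get
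\begin{equation}\label{boxdual}
\Big|\int(\Box f)f'f''\Big|\lesssim\Lambda^{-n}(\Lambda/\lambda)^{3/5}(\Lambda/\mu)^{s+s''}\|\nabla f\|_{W^s_\lambda}.
\end{equation}

\divider{Step 2. The bilinear null form.}
Let $\lambda_1\le\lambda_2$ and $\|u_1\|_{S_{\lambda_1}},\|u_2\|_{S_{\lambda_2}},\|v\|_{W^s_\lambda}\le1$. We claim that
\begin{equation}\label{null}
\Big|\int\NF(u_1,u_2)\,v\Big|\lesssim\lambda^{1-n}(\lambda/\lambda_2)^{1/3}(\lambda_2/\lambda_1)^{\sigma+s}.
\end{equation}
We may assume that $\lambda\lesssim\lambda_2$. By \eqref{highmod} with $D=\lambda_2$, the terms containing a factor $(1-T_{\le2^6\lambda_2})u_i$ contribute $O(\lambda_2^{1-n})$, which is acceptable. So we may assume that $u_1,u_2$ have time frequency $O(\lambda_2)$. We may then replace $v$ by $T_{\le2^9\lambda_2}v$, and so assume that $\|\nabla v\|_{W^s_\lambda}\lesssim\lambda_2$. Now
\[
2\int\NF(u_1,u_2)\,v=\int(\Box v)u_1u_2-\int(\Box u_2)u_1v-\int(\Box u_1)u_2v,
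\]
and we apply \eqref{boxdual} to each term.

If $\lambda_1\ll\lambda_2\sim\lambda$, the first two terms are $O(\lambda^{1-n}(\lambda_2/\lambda_1)^{\sigma+s})$, and the third is $O(\lambda^{1-n}(\lambda_1/\lambda_2)^{2/5-2\sigma})$. If $\lambda_1\sim\lambda_2$, all three are $O(\lambda_2^{1-n}(\lambda_2/\lambda)^{2/3})$. Since $n\ge2$, \eqref{null} follows in both cases. Together with \eqref{lowhigh}, it proves \eqref{tri1}.

We also obtain
\begin{equation}\label{nullmod}
\|P_\lambda Q_d\NF(u_1,u_2)\|_2\lesssim\lambda^{1-n/2}(\lambda/\lambda_2)^{1/3}(\lambda_2/\lambda_1)^\sigma\,d^{1/2}\min(1,\lambda_1/d).
\end{equation}
For $d\le\lambda_1$, this follows by duality from \eqref{null} with $s=0$, and \eqref{atom}. For $d>\lambda_1$, it follows from Lemma \ref{core} applied to $\nabla u_1$ and $\nabla u_2$.

\divider{Step 3. Proof of (\ref{tri2}).}
Let $\|u_3\|_{W_{\lambda_3}}=\|v\|_{W_1}=1$ and $\Lambda:=\jb{\lambda_3}$. Decompose $\NF(u_1,u_2)$ and $u_3v$ by frequency $\lambda\lesssim\min(\lambda_2,\Lambda)$ and modulation $d$. Use \eqref{nullmod} for the first and Lemma \ref{core} for the second. With $\mu:=\min(\lambda,\lambda_3,1)$, we have
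\[
\sum_d\min(1,\lambda_1/d)(d/\mu)^{1/10}\lesssim(\lambda_1/\mu)^{1/10}.
\]
Therefore
\[
\Big|\int\NF(u_1,u_2)u_3v\Big|\lesssim\Big(\frac{\lambda_2}{\lambda_1}\Big)^\sigma(\lambda_3+\lambda_3^{-1})^\sigma\sum_\lambda\Lambda^{1-n}\Big(\frac\lambda\Lambda\Big)^{2/5}\Big(\frac\lambda{\lambda_2}\Big)^{1/3}\Big(\frac{\lambda_1}\mu\Big)^{1/10}.
\]
The sum is dominated by its term $\lambda=\min(\lambda_2,\Lambda)$. For this term,
\[
\Lambda^{1-n}\Big(\frac\lambda\Lambda\Big)^{2/5}\Big(\frac\lambda{\lambda_2}\Big)^{1/3}\le\Lambda^{-2/3}\min(\lambda_2,\lambda_2^{-1})^{1/3},\qquad\frac{\lambda_1}\mu\le\frac{\lambda_1}{\lambda_2}\jb{\lambda_2}\jb{1/\lambda_3}.
\]
These bounds give \eqref{tri2}.

\section{Energy estimates: The proof of (\ref{energy}), (\ref{covariant})}\label{energy-sec}

To use \eqref{fluxlower} we must test the equation against $\sum_\kappa\pm P_\kappa(w_\kappa P_\kappa\psi)$. The first two lemmas show that this is a test function, although the weights may be very rough.

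If $w$ is a $\kappa$-weight, $\kappa\in\K_\theta$ and $\rho\le\theta$, then $J_\rho w$ is also a $\kappa$-weight, and
\begin{equation}\label{rough}
\int|w-J_\rho w|\,|z|^2\lesssim\rho^{-2}[z]_\kappa^2 .
\end{equation}
This is because $|w-J_\rho w|\le(K\theta)^{-1}\int_0^1\!\int j_\rho(h)|h|\,(V_\kappa w)(\cdot-t'h)\,dh\,dt'$.

\begin{lemma}[Square-summability]\label{square}
Let $\rho\le\theta/2$, and let $u=r+\sum_{\kappa'\in\K_\rho}u_{\kappa'}$. Assume that all these functions have frequency $1$, and that $u_{\kappa'}$ has Fourier support in $10B_{\kappa'}$. Then
\[
Y_\theta(u)\lesssim\Big(\sum_{\kappa'}[u_{\kappa'}]_{\kappa'}^2\Big)^{1/2}+\|r\|_2+\rho^{-2\sigma}\|u\|_X .
\]
\end{lemma}

\begin{proof}
For $\kappa\in\K_\theta$, put $z:=P_\kappa u$ and $z':=Q_{\le\rho^2}z$. By \eqref{rough} and $|w-J_\rho w|\le1$,
\[
|\F_w(z',z')-\F_{J_\rho w}(z',z')|\lesssim\rho^{-1}\|\Box z'\|_2\,[z']_\kappa .
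\]
Apply \eqref{fluxlower} to $z'$, and the second part of \eqref{fluxupper} with the weight $J_\rho w$. Dividing by $[z']_\kappa$ and returning to $z$, we get
\[
[z]_\kappa\lesssim\sup_w\Big(\int|z|^2\,V_\kappa J_\rho w\Big)^{1/2}+[z-z']_\kappa+\rho^{-1}\|\Box z'\|_2 .
\]
By \eqref{xbounds}, the last two terms have $\ell^2_\kappa$ norm $O(\rho^{-2\sigma}\|u\|_X)$. In the first term, $r$ is handled by \eqref{embed}.

The weight $V_\kappa J_\rho w$ has Fourier support in $|\Xi|\le\rho$. With respect to it, each $P_\kappa u_{\kappa'}$ is therefore orthogonal to all but $O(1)$ of the others. By \eqref{nest},
\[
\int\Big|\sum_{\kappa'}P_\kappa u_{\kappa'}\Big|^2V_\kappa J_\rho w\lesssim\sum_{\kappa':\,10B_{\kappa'}\cap B_\kappa\ne\emptyset}[u_{\kappa'}]_{\kappa'}^2 .
\]
Each $\kappa'$ occurs for $O(1)$ values of $\kappa$, and the lemma follows.
\end{proof}

\begin{lemma}\label{multiplier}
Let $u$ have Fourier support in $\frac12\le|\xi|\le2$. For each $\kappa\in\K_\theta$, let $w_\kappa$ be a $\kappa$-weight. Let $\Pi_\kappa$ be a multiplier, possibly zero, with symbol supported in $10B_\kappa$ and kernel of $L^1$ norm $O(1)$. Then $\T u:=\sum_\kappa\Pi_\kappa(w_\kappa P_\kappa u)$ is a test function, and
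\[
\|\T u\|_{W_1}\lesssim\theta^{-\gamma-2\sigma}\|u\|_{W_1}.
\]
\end{lemma}

\begin{proof}
The support condition holds because $K$ is large. Normalize $\|u\|_{W_1}=1$, and write $z_\kappa:=P_\kappa u$. By bounded overlap, the summands of $\T u$ are almost orthogonal in $L^2$, and $\T$ is bounded on $L^2$. Only modulations $d\lesssim1$ occur in $\T u$. Below, $y$ denotes a function with $\|y\|_2\le1$, modulation $\sim d$ and Fourier support in $10B_\kappa$. By \eqref{fluxlower}, $[y]_\kappa\lesssim d^{1/2}$.

\divider{Step 1. Modulations.}
We have $\|\T Q_{>d}u\|_2\lesssim d^{-1/2-\sigma}$. For $z':=Q_{\le d}z_\kappa$, \eqref{fluxupper} gives
\[
\Big|\int w_\kappa z'\cdot\Box\bar y\Big|\le|\F_{w_\kappa}(z',y)|+\|\Box z'\|_2\lesssim d^{1/2}[z']_\kappa+\|\Box z'\|_2 .
\]
By duality, $\|Q_d\Pi_\kappa(w_\kappa z')\|_2\lesssim d^{-1/2}[z']_\kappa+d^{-1}\|\Box z'\|_2$. Square-summing in $\kappa$, and using \eqref{wdef} and \eqref{xbounds}, we get
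\begin{equation}\label{tx}
\|\T u\|_X\lesssim\theta^{-\gamma}.
\end{equation}

\divider{Step 2. Fluxes.}
Fix another angular scale $\theta'$, and put $\rho:=\frac12\min(\theta,\theta')$. Let $\T'$ be defined like $\T$, with the weights $J_\rho w_\kappa$. By \eqref{rough} and Cauchy--Schwarz,
\[
\Big|\int(w_\kappa-J_\rho w_\kappa)\,z_\kappa\cdot\bar y\Big|\lesssim\rho^{-2}d^{1/2}[z_\kappa]_\kappa .
\]
Combine this with \eqref{tx}, which holds for both $\T$ and $\T'$:
\[
\|Q_d(\T-\T')u\|_2\lesssim\theta^{-\gamma}\min(\rho^{-2}d^{1/2},\,d^{-1/2-\sigma}).
\]
By \eqref{embed}, splitting the sum at $d=\rho^2$, we get $Y_{\theta'}((\T-\T')u)\lesssim\theta^{-\gamma}\rho^{-2\sigma}$.

Next write $\T'u=\sum_{\kappa'\in\K_\rho}\T'P_{\kappa'}u+\T'u^\far$. The function $\T'P_{\kappa'}u$ has Fourier support in $10B_{\kappa'}$ and consists of $O(1)$ terms. Hence $[\T'P_{\kappa'}u]_{\kappa'}\lesssim[P_{\kappa'}u]_{\kappa'}$. By Lemma \ref{square} and \eqref{tx}, we conclude that
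\[
Y_{\theta'}(\T u)\lesssim\rho^{-\gamma}+\theta^{-\gamma}\rho^{-2\sigma}\lesssim(\theta')^{-\gamma}\theta^{-\gamma-2\sigma}.
\]

\divider{Step 3. Energy.}
Only $O(1)$ boxes of $\K_{\theta_0}$ are relevant, and $\T u$ has bounded Fourier support. Hence
\[
\|\T u\|_{L^\infty_tL^2_x}\lesssim Y_{\theta_0}(\T u)+\|(\T u)^\far\|_2 .
\]
The lemma now follows from \eqref{wequiv}.
\end{proof}

For $u$ of frequency $1$, \eqref{wequiv} gives
\begin{equation}\label{sequiv}
\|u\|_{S_1}\lesssim\|\nabla u\|_{L^\infty_tL^2_x}+\sup_d\jb{1/d}^{-\sigma}d^{-1/2}\|Q_d\Box u\|_2+\sup_\theta\theta^\gamma Y_\theta(u).
\end{equation}

\begin{proof}[Proof of \eqref{energy}]
Rescale to $\lambda=1$. The first two terms of \eqref{sequiv} are $O(\|\Box u\|_{L^1_tL^2_x})$, by the usual energy inequality and the dual of \eqref{modbern}. The third is finite by \eqref{embed}. Choose nearly extremal weights in \eqref{fluxlower}, and $\Pi_\kappa=\pm P_\kappa$ with suitable signs. By Lemma \ref{multiplier},
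\[
Y_\theta(u)^2\lesssim\Big|\int\Box u\cdot\overline{\T u}\Big|\lesssim\theta^{-2\gamma}\|\Box u\|_{L^1_tL^2_x}\|u\|_{S_1}.
\]
Inserting this into \eqref{sequiv} gives \eqref{energy}.
\end{proof}

\begin{proof}[Proof of \eqref{covariant}]
We suppress the index $k$, and write
\[
{\bf A}^\alpha:=\Omega_\lo\partial^\alpha\phi_\lo,\qquad\Sigma:=\|\psi\|_{S_1},\qquad D:=\|\nabla\psi(0)\|_{L^2_x}+\|\E\|_N+\eps\Sigma .
\]
Note that $\|{\bf A}\|_\infty\lesssim\eps$, and that $\Sigma$ is finite by \eqref{energy}. It suffices to prove $\Sigma\lesssim D$, since $\eps\Sigma$ can then be absorbed.

\divider{Step 1. Smooth the connection.}
Put $\phi^\flat_\mu:=T_{\le\mu^{1/5}}\phi_\mu$. For $\nu\le\ell$, define the real antisymmetric matrix fields
\[
A_\nu^\alpha:=\Omega_{\le\nu}\sum_{\mu\le\nu^4}\partial^\alpha\phi_\mu^\flat .
\]
Then $\|A_\nu\|_\infty\lesssim\eps\nu^4$. We claim that for $u$ of frequency $1$,
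\begin{align}
\|({\bf A}^\alpha-A_\nu^\alpha)\partial_\alpha u\|_N&\lesssim\eps\nu^{-8\sigma}\|u\|_{S_1},\label{a1}\\
\|(\nabla A_\nu^\alpha)\partial_\alpha u\|_N&\lesssim\eps\nu^{1/5}\|u\|_{S_1},\label{a2}\\
\|(\partial_\alpha A_\nu^\alpha)u\|_N&\lesssim\eps\nu^{1/5}\|u\|_{W_1}.\label{a3}
\end{align}
In proving these we omit the factor $\eps$ and the norm of $u$.

For \eqref{a1}, write
\[
{\bf A}^\alpha-A^\alpha_\nu=\Omega_\lo\sum_{\nu^4<\mu\le\ell}\partial^\alpha\phi_\mu+\sum_{\nu<\mu'\le\ell}(P_{\mu'}\Omega)\,\partial^\alpha\phi_{\le\nu^4}+\Omega_{\le\nu}\sum_{\mu\le\nu^4}\partial^\alpha(\phi_\mu-\phi^\flat_\mu).
\]
By \eqref{tri1}, the first term contributes $\sum_{\mu>\nu^4}\mu^{-2\sigma}\lesssim\nu^{-8\sigma}$. By \eqref{tri2}, the second contributes $\nu^{1/5-1/8}$. In the third, use \eqref{lowhigh} to absorb $\Omega_{\le\nu}$ into the test function. Since $\phi_\mu-\phi_\mu^\flat$ has modulation $\gtrsim\mu^{1/5}$, \eqref{highmod} then gives $\sum_{\mu\le\nu^4}\mu\cdot\mu^{-3/5}\mu^{-1/5}\lesssim1$.

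For \eqref{a2}, if the derivative falls on $\Omega_{\le\nu}$, then \eqref{tri2} gives $\sum_{\mu'\le\nu}\sum_{\mu\le\nu^4}(\mu')^{7/8}\mu^{1/20}$. Otherwise we use $\|\nabla\phi^\flat_\mu\|_{S_\mu}\lesssim\eps\mu^{1/5}$ and \eqref{tri1}, and get $\sum_{\mu\le\nu^4}\mu^{1/5-2\sigma}$. Both sums are $O(\nu^{1/5})$.

For \eqref{a3}, we have
\[
\partial_\alpha A^\alpha_\nu=\sum_{\mu\le\nu^4}\big(\NF(\Omega_{\le\nu},\phi^\flat_\mu)+\Omega_{\le\nu}\Box\phi^\flat_\mu\big).
\]
The null forms contribute $\nu^{1/5}$, by \eqref{tri2} with $u_3=u$. The other terms contribute $\sum_{\mu\le\nu^4}\mu^{2/5-2\sigma}$, by \eqref{lowhigh} and \eqref{boxdual}.

\divider{Step 2. Control the energy.}
Take $A=A_\ell$. By \eqref{a1}, $\Box\psi+2A^\alpha\partial_\alpha\psi$ agrees on $I\times\R^n$ with a function of $N$ norm $O(D)$. By antisymmetry,
\begin{align*}
2A^\alpha\partial_\alpha\psi\cdot\partial_t\psi={}&\partial_t(A^\alpha\partial_\alpha\psi\cdot\psi)-\partial_\alpha(A^\alpha\partial_t\psi\cdot\psi)\\
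&-(\partial_tA^\alpha)\partial_\alpha\psi\cdot\psi+(\partial_\alpha A^\alpha)\partial_t\psi\cdot\psi .
\end{align*}
Multiply the equation by $\partial_t\psi$ and integrate over $[0,t]\times\R^n$, with $t\in I$. The first two terms on the right give boundary terms of size $O(\eps\Sigma^2)$. The last two also contribute $O(\eps\Sigma^2)$, by \eqref{a2}, \eqref{a3} and \eqref{cutoff}. By \eqref{cutoff}, the forcing term contributes $O(D\Sigma)$. Using \eqref{ext} outside $I$, we obtain
\begin{equation}\label{e1}
\|\nabla\psi\|_{L^\infty_tL^2_x}\lesssim D':=D+(D\Sigma)^{1/2}.
\end{equation}

Define $G$ on all of $\R^{1+n}$ by
\[
G:=\Box\psi+2{\bf A}^\alpha\partial_\alpha\psi .
\]
On $I\times\R^n$ it equals $\E$. On the complement it has $L^1_tL^2_x$ norm $O(D')$, by \eqref{ext}. Hence $\|G\|_N\lesssim D'$, by \eqref{cutoff}.

\divider{Step 3. Control the modulations.}
Let $y$ be a test function of modulation $\sim d$ with $\|y\|_2=d^{-1/2}$. By \eqref{atom}, $\|y\|_{W^0_1}\lesssim1$, so $|\int G\cdot y|\lesssim D'$. By \eqref{lowhigh} and the trivial $L^2$ bound,
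\[
\|Q_{d'}(\Omega_\lo y)\|_2\lesssim\max(d,d')^{-1/2}.
\]
Hence \eqref{nullmod} gives
\[
\Big|\int{\bf A}^\alpha\partial_\alpha\psi\cdot y\Big|\lesssim\eps\Sigma\sum_{\mu\le\ell}\mu^{-\sigma}\sum_{d'}\min(1,d'/d)^{1/2}\min(1,\mu/d').
\]
The inner sum is $O((\mu/d)^{1/2})$ for $\mu\le d$, and $O(\log(2\mu/d))$ for $\mu>d$. So the double sum is $O(\jb{1/d}^\sigma)$. By duality,
\begin{equation}\label{e2}
\|Q_d\Box\psi\|_2\lesssim d^{1/2}\jb{1/d}^\sigma D' .
\end{equation}

\divider{Step 4. Control the fluxes.}
Fix $\theta$, and take $\nu:=\theta^{5n+10}$ and $A=A_\nu$. By \eqref{a1},
\[
\Box\psi=G'-2A^\alpha\partial_\alpha\psi,\qquad\|G'\|_N\lesssim\nu^{-8\sigma}D' .
\]
Put $z_\kappa:=P_\kappa\psi$. Choose nearly extremal weights $w_\kappa$ in \eqref{fluxlower}, and $\Pi_\kappa=\pm P_\kappa$ with suitable signs. Then
\[
Y_\theta(\psi)^2\lesssim\Big|\int G'\cdot\overline{\T\psi}\Big|+\sum_\kappa|R_\kappa|,\qquad R_\kappa:=\Ima\int w_\kappa\,P_\kappa(A^\alpha\partial_\alpha\psi)\cdot\bar z_\kappa .
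\]
Since $(40n+82)\sigma\le\gamma$, Lemma \ref{multiplier} shows that the first term is
\[
\lesssim\nu^{-8\sigma}\theta^{-\gamma-2\sigma}D'\Sigma\le\theta^{-2\gamma}D'\Sigma .
\]
Only $O(\theta^{-n})$ of the $z_\kappa$ are non-zero. We shall show that
\begin{equation}\label{rk}
|R_\kappa|\lesssim\eps\theta^{-2}\nu^{1/5}\Sigma^2=\eps\theta^n\Sigma^2 .
\end{equation}

We drop the subscript on $z$ and $w$. Choose a real even $\zeta$ with $\|\zeta\|_{L^1}\lesssim1$, whose Fourier transform equals $1$ on $B_\kappa-B_\kappa$ and is supported in $2(B_\kappa-B_\kappa)$. In $R_\kappa$ we may replace $w$ by $\tilde w:=\zeta*w$, because the other factor has Fourier support in $B_\kappa-B_\kappa$.

The function $\tilde wz$ has Fourier support in $5B_\kappa$. It is therefore an average, against $\zeta(h)\,dh$, of functions $\Pi(w(\cdot-h)z)$, where $\Pi$ is a bump multiplier adapted to $10B_\kappa$. By Lemma \ref{multiplier} and the definition of a $\kappa$-weight,
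\begin{equation}\label{wz}
\|\tilde wz\|_{W_1}\lesssim\theta^{-2\gamma}\Sigma,\qquad\int|\nabla\tilde w|\,|z|^2\lesssim\theta^{-1}[z]_\kappa^2\lesssim\theta^{-1-2\gamma}\Sigma^2 .
\end{equation}

If $k_\kappa$ is the kernel of $P_\kappa$, then
\[
P_\kappa(A^\alpha\partial_\alpha\psi)-A^\alpha\partial_\alpha z=-\int_0^1\!\!\int k_\kappa(h)\,(h\cdot\nabla A^\alpha)(\cdot-t'h)\,\partial_\alpha\psi(\cdot-h)\,dh\,dt' .
\]
By \eqref{a2}, this has $N$ norm $O(\eps\theta^{-1}\nu^{1/5}\Sigma)$. By \eqref{wz}, its contribution obeys \eqref{rk}. For the remaining term, antisymmetry gives
\[
2i\Ima(A^\alpha\partial_\alpha z\cdot\bar z)=\partial_\alpha(A^\alpha z\cdot\bar z)-(\partial_\alpha A^\alpha)z\cdot\bar z .
\]
Integrating by parts, we find
\[
\Big|\Ima\int\tilde w\,A^\alpha\partial_\alpha z\cdot\bar z\Big|\lesssim\|A\|_\infty\int|\nabla\tilde w|\,|z|^2+\|(\partial_\alpha A^\alpha)z\|_N\|\tilde wz\|_{W_1}.
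\]
By \eqref{a3} and \eqref{wz}, this also obeys \eqref{rk}. We conclude that
\begin{equation}\label{e3}
\theta^\gamma Y_\theta(\psi)\lesssim(D'\Sigma)^{1/2}.
\end{equation}

\divider{Step 5. Conclusion.}
Insert \eqref{e1}, \eqref{e2} and \eqref{e3} into \eqref{sequiv}. We get $\Sigma\lesssim D'+(D'\Sigma)^{1/2}$. Hence $\Sigma\lesssim D'=D+(D\Sigma)^{1/2}$, and so $\Sigma\lesssim D$.
\end{proof}

This finishes the proof of Theorem \ref{spaces}, and with it the proof of Theorem \ref{main}.

\end{document}
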